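\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prt}{\partial}
\numberwithin{equation}{section}

\begin{document}

\title{Intrinsic Gaussian representation of the transition probability density of symmetric L\'evy processes\\ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For an arbitrary symmetric L\'evy process in $\rn$ with a bounded transition probability density, we prove that $p_t(x-y)=p_t(0)\exp(-\delta_t^2(x-y))$, where $\delta_t(x-y)$ is a metric. This settles a conjecture of Jacob, Knopova, Landwehr and Schilling. No scaling, isotropy or absolute continuity of the L\'evy measure is assumed. In the same generality we prove the Li--Yau inequality with the optimal constant, and a global parabolic Harnack inequality which has exactly the Brownian form. They hold for all non-negative solutions of the heat equation, because we also prove Widder's theorem for every L\'evy operator. As an application, we give two-sided Gaussian bounds, in an averaged form, for L\'evy type processes with measurable coefficients.
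\end{abstract}

\section{Introduction}

A L\'evy process $X=(X_t)_{t\ge0}$ in $\rn$, $X_0=0$, is determined by its generator
\begin{equation}\label{gener}
\begin{split}
Lg(x)&=a\cdot\nabla g(x)+\sum_{j,k=1}^nQ_{jk}\frac{\prt^2g(x)}{\prt x_j\prt x_k}\\
&\quad+\int\big(g(x+u)-g(x)-\nabla g(x)\cdot u\I_{\{\|u\|\le1\}}\big)\mu(du),
\end{split}
\end{equation}
where $a\in\rn$, the matrix $Q$ is symmetric and positive semi-definite, and $\mu$ is a L\'evy measure. Equivalently, $\Ee e^{i\xi\cdot X_t}=e^{-tq(\xi)}$ with
\[
q(\xi)=-ia\cdot\xi+\xi\cdot Q\xi+\int\big(1-e^{i\xi\cdot u}+i\xi\cdot u\I_{\{\|u\|\le1\}}\big)\mu(du).
\]
The process is \emph{symmetric} if $a=0$ and $\mu$ is invariant under $u\mapsto-u$. Letting the triplet $(a,Q,\mu)$ depend on $x$ leads to \emph{L\'evy type processes}; see \cite{Sa99} and \cite{BSW} for the background.

Estimates for diffusions are modelled on the formula $p_t(x)=p_t(0)e^{-\|x\|^2/4t}$ for the transition probability density in the case $L=\Delta$. For jump processes there has been no such common model. Knopova and Kulik \cite{KK13} showed that a bound $p_t(x)\le C\rho_t^nf(\rho_tx)$, with a scaling function $\rho_t$ and one integrable shape function $f$, fails in general. They replaced it by a \emph{compound kernel} bound, on which they based the parametrix construction of L\'evy type processes in \cite{KK17}. This theory requires a regularity condition on $\mu$, recalled as \textbf{A1} below, and its lower bound is confined to a neighbourhood of the diagonal.

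Jacob, Knopova, Landwehr and Schilling \cite{JKLS} proposed to keep the Gaussian shape and to let the process choose the geometry. For a symmetric process, $p_t(0)$ is expressed through the volumes of balls in the metric $\sqrt{q(\xi-\eta)}$. Their conjecture is that the off-diagonal decay is geometric too: in the identity
\begin{equation}\label{gauss}
p_t(x-y)=p_t(0)\,e^{-\delta_t^2(x-y)},
\end{equation}
the function $\delta_t(x-y)$ is a \emph{metric}. They verified this for classes of examples in which $\delta_t^2$ is a negative definite function; see also \cite{BJ16}. That method cannot cover all processes. For $q(\xi)=|\xi|^\alpha$, $n=1$, $1<\alpha<2$, it would make the density $ce^{-|\xi|^\alpha}$ infinitely divisible, which its light tails exclude \cite[Th.~26.1]{Sa99}.

The goal of this paper is to prove the conjecture for \emph{all} symmetric L\'evy processes with bounded densities, and to show that $\delta_t$ does the work of the Euclidean distance in the theory of the heat equation. For example, every non-negative solution of $\prt_tv=Lv$ in $(0,T)\times\rn$ satisfies
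\begin{equation}\label{har0}
v(s,x)\le v(t,y)\,\frac{p_s(0)}{p_t(0)}\,e^{\delta_{t-s}^2(x-y)},\qquad 0<s<t<T.
\end{equation}
For $L=\Delta$ this is the classical sharp Harnack inequality, with the factor $(t/s)^{n/2}e^{\|x-y\|^2/4(t-s)}$. In \eqref{har0} the L\'evy measure may be singular, lacunary or strongly anisotropic.

The argument has three steps. First, we prove a lower bound for $p_t(x+u)p_t(x-u)$, which we call the \emph{duplication inequality}. In the symmetric case it says that $\delta_t^2$ satisfies one half of the parallelogram law. Second, we show that this half already implies the triangle inequality for $\delta_t$. Third, we prove that non-negative solutions are mixtures of transition densities, so that estimates for the density pass to them.

The first step owes much to earlier work. The parallelogram inequality was proved for Gaussian sums over lattices by Regev and Stephens-Davidowitz \cite{RSD}, and Price \cite{Pr17} carried it to heat kernels of finite Abelian Cayley graphs. Its version \eqref{par} for symmetric processes in $\rn$ is the counterpart of their result. Our proof combines their use of the Cauchy--Schwarz inequality with Ginibre's doubling of variables \cite{Gi70}. The monotonicity of $p_t(x)/p_t(0)$ in $t$ also goes back to these papers. To our knowledge, the non-symmetric duplication inequality, the metric property and the remaining theorems below are new.

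We now review the related results. Density estimates under structural assumptions on $\mu$ can be found, for instance, in \cite{W07}, \cite{BGR14}, \cite{KSz15}, \cite{KK13}, and for L\'evy type processes in \cite{CZ16}, \cite{KK17}.

The classical differential Harnack inequalities are due to Li and Yau \cite{LY86} and Hamilton \cite{Ha93}; for graphs see \cite{BHL15}. Garofalo \cite{Ga19} asked for a non-local version. Weber and Zacher \cite{WZ23} reduced the problem to the heat kernel, a reduction we also use, and proved that $(-\Delta)^{\alpha/2}\ln v\le C/t$ for the fractional heat equation. Their constant is a supremum, which they evaluated for $\alpha=1$. The local Harnack inequality fails for some stable processes with singular L\'evy measures \cite{BS05}, so it matters that solutions in \eqref{har0} are global in space. Wang's Harnack inequality \cite{Wa97} has been studied for L\'evy noise under lower bounds on $\mu$ by absolutely continuous measures, see \cite{WW14}.

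Widder's theorem \cite{Wi44} was extended to the fractional Laplacian in \cite{BPSV}, \cite{BSV}, and to classes of L\'evy operators with controlled kernels in \cite{GQS}. Our proof uses no kernel estimates. Like the classical probabilistic proof of the Choquet--Deny theorem, it rests on the exchangeability of increments.

Section~\ref{set} contains the notation, an outline of the method and the statements. The duplication inequality is proved in Section~\ref{sdup}, and the conjecture in Section~\ref{smet}. Non-negative solutions are described in Section~\ref{swid}, and the inequalities for them are derived in Section~\ref{shar}. Section~\ref{sbounds} is devoted to the upper and lower bounds.

\section{The main results: outline and statements}\label{set}

\subsubsection*{Notation}

We write $|A|$ for the Lebesgue measure of $A\subset\rn$, and $g\asymp h$ if $g/h$ stays between two positive constants. The Gaussian density with characteristic function $e^{-\eps\|\xi\|^2}$ is $\gamma_\eps$. The space $C^2_\infty(\rn)$ consists of the $C^2$-functions which vanish at infinity with their derivatives up to order two. We put $S_tg(x)=\Ee g(x+X_t)$, and $(\mathcal F_t)$ is the natural filtration of $X$.

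\subsection{The model and the plan of the proof}

Several results do not need symmetry. Let $\lambda(du)=\mu(du)+\mu(-du)$ and $\phi=\sqrt{d\mu/d\lambda}$. Define the geometric mean of $\mu$ and its reflection, and the corresponding exponent, by
\[
\mu^\sharp(du):=\phi(u)\phi(-u)\lambda(du),\qquad
q^\sharp(\xi):=\xi\cdot Q\xi+\int(1-\cos(\xi\cdot u))\mu^\sharp(du).
\]
If $X$ is symmetric, then $\mu^\sharp=\mu$ and $q^\sharp=q$. Our basic assumption is the following.

\begin{itemize}
\item[\textbf{B.}] $e^{-tq^\sharp}\in L_1(\rn)$ for every $t>0$.
\end{itemize}

\noindent For a symmetric process, \textbf{B} says precisely that each $X_t$, $t>0$, has a bounded density. Indeed, if $p_t\le C$, then $(2\pi)^{-n}\int e^{-tq(\xi)-\eps\|\xi\|^2}d\xi=(p_t*\gamma_\eps)(0)\le C$ for all $\eps>0$. The converse follows by Fourier inversion.

Since $\mu^\sharp\le\lambda/2$, we have $q^\sharp\le\mathrm{Re}\,q$. Hence under \textbf{B} the processes with exponents $q$ and $q^\sharp$ have densities $p_t(x)$ and $p^\sharp_t(x)$, which are jointly continuous and vanish as $\|x\|\to\infty$. Put
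\[
D(t):=p_t^\sharp(0),\qquad f_t(x):=\frac{p_t^\sharp(x)}{D(t)},\qquad \delta_t(x):=\sqrt{-\ln f_t(x)}.
\]
Let $\pi_t$ be the probability measure proportional to $e^{-tq^\sharp(\xi)}d\xi$. Then
\begin{gather}
f_t(x)=\int\cos(\xi\cdot x)\,\pi_t(d\xi),\label{fpi}\\
-\frac{D'(t)}{D(t)}=\int q^\sharp\,d\pi_t=\int\xi\cdot Q\xi\,\pi_t(d\xi)+\int(1-f_t(u))\mu^\sharp(du)<\infty.\label{Dpi}
\end{gather}

The idea of the proof is easiest to see for a symmetric compound Poisson process $X$ and its independent copy $X'$. The processes $X+X'$ and $X-X'$ jump at the same times, and their jumps agree up to sign. Given the unsigned jumps, they are independent and identically distributed. So their joint law at time $t$ is a positive semi-definite kernel. The same holds in general if $X'$ has the exponent $q^\sharp$, and the Cauchy--Schwarz inequality for this kernel is the duplication inequality
\begin{equation}\label{dup}
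p_t(x+u)\,p_t(x-u)\ge e^{-2\delta_t^2(u)}\,p_t(x)^2.
\end{equation}
To get the triangle inequality, we treat $\delta_t^2$ on the group generated by two points as if it were a binary quadratic form, and run the reduction algorithm of Lagrange and Gauss. If the triangle inequality failed, the algorithm would reach a negative value of $\delta_t^2$.

\subsection{Main results}

\begin{theorem}\label{t1}
Let $X$ be a symmetric L\'evy process satisfying \textbf{B}. Then $p_t>0$, the representation \eqref{gauss} holds, and for all $s,t>0$:
\begin{itemize}
\item[a)] $(x,y)\mapsto\delta_t(x-y)$ is a metric on $\rn$, which generates the Euclidean topology and has compact closed balls;
\item[b)] for all $x,y\in\rn$,
\begin{align}
\delta_t^2(x+y)+\delta_t^2(x-y)&\le2\delta_t^2(x)+2\delta_t^2(y),\label{par}\\
\delta_{s+t}^2(x+y)&\le\delta_s^2(x)+\delta_t^2(y).\label{action}
\end{align}
\end{itemize}
\end{theorem}

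Next we turn to the heat equation. By a \emph{non-negative solution} we mean a function $v\ge0$ of class $C^{1,2}$ in $(0,T)\times\rn$ such that $\prt_tv=Lv$ at every point. In particular, the integral in \eqref{gener} is finite. No other restriction on growth is imposed. A Borel function $v:(0,T)\times\rn\to[0,\infty)$ is called \emph{caloric} if $v(t,\cdot)=S_{t-s}v(s,\cdot)$ whenever $0<s<t<T$.

\begin{theorem}\label{t2}
Let $L$ be any operator of the form \eqref{gener}.
\begin{itemize}
\item[a)] Every non-negative solution is caloric.
\item[b)] If a non-negative solution is continuous on $[0,T)\times\rn$, then $v(t,\cdot)=S_tv(0,\cdot)$. In particular, it is determined by its initial value.
\item[c)] Under \textbf{B}, every caloric function has the form $v(t,x)=\int p_t(z-x)\varpi(dz)$ with a Radon measure $\varpi\ge0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t3}
Suppose that \textbf{B} holds. Then every caloric function, and hence every non-negative solution, satisfies for $0<s<t<T$ and $x,y,u\in\rn$
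\begin{gather}
v(t,x+u)\,v(t,x-u)\ge e^{-2\delta_t^2(u)}\,v(t,x)^2,\label{ham}\\
v(s,x)\le v(t,y)\,\frac{D(s)}{D(t)}\cdot\frac{D(t-s)}{p_{t-s}(x-y)}.\label{har}
\end{gather}
If $X$ is symmetric, then \eqref{har} coincides with \eqref{har0}.
\end{theorem}

\begin{remark}
Inequality \eqref{har0} is an equality for $v(t,x)=p_t(x)$ at $x=y=0$. For symmetric processes, \textbf{B} is necessary for any inequality of this kind. Indeed, suppose that $S_sg(0)\le CS_tg(y)$ for all bounded Borel $g\ge0$ and all $y$ in a set $A$ with $0<|A|<\infty$. Integration over $A$ gives $\Ee g(X_s)\le C|A|^{-1}\int g$, so $X_s$ has a bounded density. Without symmetry, the existence of a bounded density is not enough: the density of a stable subordinator vanishes on a half-line, which rules out any analogue of \eqref{ham} with a positive factor.
\end{remark}

In the next theorem the jump part of $L\ln v$ is understood as
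\[
\frac12\int\ln\frac{v(t,x+u)\,v(t,x-u)}{v(t,x)^2}\,\mu(du)\in[-\infty,\infty).
\]

\begin{theorem}\label{t4}
Let $X$ be symmetric and satisfy \textbf{B}. Then every positive solution $v$ satisfies, at each point $(t,x)$,
\begin{gather}
\frac{\nabla v\cdot Q\nabla v}{v^2}+\frac1{2v}\int\Big(\sqrt{v(t,x+u)}-\sqrt{v(t,x-u)}\Big)^2\mu(du)-\frac{\prt_tv}{v}\le-\frac{D'(t)}{D(t)},\label{ly1}\\
-L\ln v\le\int\xi\cdot Q\xi\,\pi_t(d\xi)+\int\delta_t^2(u)\,\mu(du).\label{ly2}
\end{gather}
For every such process and every $t$, both right-hand sides are the best possible. The one in \eqref{ly2} may be infinite.
\end{theorem}

\begin{remark}
For a non-degenerate symmetric $\alpha$-stable process with an arbitrary spectral measure we have $D(t)=D(1)t^{-n/\alpha}$, so the right-hand side of \eqref{ly1} is $n/(\alpha t)$. For $L=\Delta$ both \eqref{ly1} and \eqref{ly2} reduce to the inequality of Li and Yau. For the fractional Laplacian, \eqref{ly2} identifies the optimal constant in the inequality of \cite{WZ23}, for all $\alpha\in(0,2)$, as $\int\ln(p_1(0)/p_1(u))\,\mu(du)$.
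\end{remark}

Wang's inequality holds in the same generality. When $r/(r-1)$ is an integer, its form is exactly the Brownian one.

\begin{theorem}\label{t5}
Suppose that \textbf{B} holds. Let $r>1$, and let $k$ be the smallest integer such that $k\ge r/(r-1)$. Then for every Borel function $g\ge0$
\[
\big(S_tg(x)\big)^r\le e^{k\delta_t^2(x-y)}\,S_t(g^r)(y),\qquad t>0,\quad x,y\in\rn.
\]
\end{theorem}

We now determine when the diagonal factor in \eqref{gauss} is governed by the same metric. Put $B_t:=\{x:\delta_t(x)\le1\}$.

\begin{theorem}\label{t6}
Let $X$ be symmetric and satisfy \textbf{B}, and let $t_0\in(0,\infty]$. The following statements, with constants independent of $t\in(0,t_0)$, are equivalent:
\begin{itemize}
\item[i)] $p_t(0)\le Cp_{2t}(0)$;
\item[ii)] $p_t(x)\asymp|B_t|^{-1}e^{-\delta_t^2(x)}$, $x\in\rn$;
\item[iii)] $v(t,x)\le Cv(2t,y)$ whenever $x-y\in B_t$ and $v$ is caloric in $(0,\infty)\times\rn$.
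\end{itemize}
\end{theorem}

The triangle inequality turns estimates for probabilities of balls into pointwise estimates for the density. We state this in the setting of \cite{KK17}. Let
\[
q^*(r):=\sup_{\|l\|=1}\int\big[(rl\cdot u)^2\wedge1\big]\mu(du),\qquad\rho_t:=\inf\{r:q^*(r)=1/t\}.
\]
The condition used there is the following.
\begin{itemize}
\item[\textbf{A1.}] For some $\beta>1$ and all large $r$ one has $q^*(r)\le\beta\inf_{\|l\|=1}\int_{|rl\cdot u|\le1}(rl\cdot u)^2\mu(du)$.
\end{itemize}

\begin{corollary}\label{cor}
Let $X$ be symmetric.
\begin{itemize}
\item[a)] If \textbf{B} holds and $\sigma_t^2:=\int\|\xi\|^2\pi_t(d\xi)<\infty$, then $\delta_t$ is Lipschitz with constant $\sigma_t/\sqrt2$. In particular, for all $x\in\rn$,
\[
p_t(x)\ge p_t(0)e^{-\sigma_t^2\|x\|^2/2},\qquad\|\nabla p_t(x)\|\le\sqrt2\,\sigma_t\,\delta_t(x)\,p_t(x).
\]
\item[b)] If $Q=0$ and \textbf{A1} holds, then
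\[
\Big|\delta_t(x)-\sqrt{-\ln\Pp\big(\|X_t-x\|\le1/\rho_t\big)}\Big|\le C,\qquad t\in(0,1],\quad x\in\rn.
\]
\end{itemize}
\end{corollary}

Finally, we apply the method to L\'evy type processes. Let $X$ be symmetric with $Q=0$, and consider
\[
\mathcal Lg(x)=\frac12\int\big(g(x+u)+g(x-u)-2g(x)\big)m(x,u)\mu(du),\qquad0<b_1\le m(x,u)\le b_2.
\]
This is the operator of \cite{KK17} with a symmetric kernel and no drift. We do not assume \textbf{A1}, and $m$ is only measurable. Accordingly, the bounds concern the law of the process averaged against a Gaussian in the intrinsic metric. We make no claim about a density.

\begin{theorem}\label{t7}
Suppose that \textbf{B} holds, and let $Y$ be any c\`adl\`ag solution to the martingale problem for $(\mathcal L,C^2_\infty(\rn))$ with $Y_0=x$. Then for all $s,t>0$ and $y\in\rn$
\[
\Big(\frac{D(s+b_1t)}{D(s)}\Big)^{b_2/b_1}e^{-\delta^2_{s+b_1t}(x-y)}\le\Ee e^{-\delta_s^2(Y_t-y)}\le\Big(\frac{D(s+b_2t)}{D(s)}\Big)^{b_1/b_2}e^{-\delta^2_{s+b_2t}(x-y)}.
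\]
For $b_1=b_2$ the two bounds coincide.
\end{theorem}

\section{The duplication inequality}\label{sdup}

\begin{lemma}\label{psd}
For every L\'evy process and every $t>0$ the kernel
\[
\Psi(\xi,\eta):=\exp\big(-tq(\xi-\eta)-tq^\sharp(\xi+\eta)\big),\qquad\xi,\eta\in\rn,
\]
is Hermitian and positive semi-definite.
\end{lemma}

\begin{proof}
Restricting $\mu$ to $\{\|u\|>\eps\}$ restricts $\mu^\sharp$ to the same set, and the resulting kernels converge to $\Psi$ pointwise as $\eps\to0$. So we may assume that $\mu$ is finite. Put
\[
e_u(\xi):=\phi(u)e^{i\xi\cdot u}+\phi(-u)e^{-i\xi\cdot u}.
\]
Then
\[
e_u(\xi)\overline{e_u(\eta)}=\phi(u)^2e^{i(\xi-\eta)\cdot u}+\phi(-u)^2e^{-i(\xi-\eta)\cdot u}+2\phi(u)\phi(-u)\cos((\xi+\eta)\cdot u).
\]
Since $\lambda$ is symmetric and $\phi^2\lambda=\mu$, this gives
\[
G(\xi,\eta):=\frac12\int e_u(\xi)\overline{e_u(\eta)}\,\lambda(du)=\int e^{i(\xi-\eta)\cdot u}\mu(du)+\int\cos((\xi+\eta)\cdot u)\,\mu^\sharp(du).
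\]
The Gaussian parts of $q(\xi-\eta)$ and $q^\sharp(\xi+\eta)$ add up to $2\xi\cdot Q\xi+2\eta\cdot Q\eta$. Hence
\[
\Psi(\xi,\eta)=e^{th(\xi)}\,\overline{e^{th(\eta)}}\,e^{tG(\xi,\eta)},
\]
where
\[
h(\xi)=i\xi\cdot\Big(a-\int_{\|u\|\le1}u\,\mu(du)\Big)-2\xi\cdot Q\xi-\frac{\mu(\rn)+\mu^\sharp(\rn)}2.
\]
The Gram kernel $G$ is positive semi-definite. By Schur's theorem on pointwise products, so are $e^{tG}=\sum_kt^kG^k/k!$ and $\Psi$.
\end{proof}

\begin{lemma}\label{ldup}
Under \textbf{B}, the densities $p_t$ and $p_t^\sharp$ are strictly positive, and \eqref{dup} holds for all $t>0$ and $x,u\in\rn$.
\end{lemma}

\begin{proof}
Let $X^\sharp$ be a L\'evy process with the exponent $q^\sharp$, independent of $X$. The vector $(V,W):=(X_t+X_t^\sharp,X_t-X_t^\sharp)$ has the density $2^{-n}K$, where
\[
K(z,z'):=p_t\Big(\frac{z+z'}2\Big)\,p_t^\sharp\Big(\frac{z-z'}2\Big).
\]
This kernel is bounded, continuous and symmetric. Also, $\Ee e^{i\xi\cdot V-i\eta\cdot W}=\Psi(\xi,\eta)$.

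Fix points $z_1,z_2$ and real numbers $c_1,c_2$. The function $F=c_1\gamma_\eps(\cdot-z_1)+c_2\gamma_\eps(\cdot-z_2)$ can be written as $F(z)=\int\varphi(\xi)e^{i\xi\cdot z}d\xi$ with a Schwartz function $\varphi$. By Lemma~\ref{psd},
\[
2^{-n}\iint K(z,z')F(z)F(z')\,dz\,dz'=\Ee F(V)\overline{F(W)}=\iint\varphi(\xi)\overline{\varphi(\eta)}\,\Psi(\xi,\eta)\,d\xi\,d\eta\ge0.
\]
As $\eps\to0$ we get $\sum_{j,k}c_jc_kK(z_j,z_k)\ge0$. Therefore $K(z_1,z_2)^2\le K(z_1,z_1)K(z_2,z_2)$. For $z_1=x+u$ and $z_2=x-u$ this reads
\begin{equation}\label{dup2}
p_t(x)^2f_t(u)^2\le p_t(x+u)\,p_t(x-u),
\end{equation}
which is \eqref{dup}.

Applying \eqref{dup2} to the symmetric process $X^\sharp$ with $x=u$, we get $f_t(2u)\ge f_t(u)^4$. Since $f_t$ is positive near the origin, it is positive everywhere. Now choose $x$ with $p_t(x)>0$. Then \eqref{dup2} shows that $p_t(x+u)>0$ for every $u$.
\end{proof}

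The next lemma is the source of both \eqref{action} and \eqref{har}.

\begin{lemma}\label{conv}
Suppose that \textbf{B} holds. Let $s>0$, $x\in\rn$, and let a Borel function $g\ge0$ satisfy $g(x+u)g(x-u)\ge f_s(u)^2g(x)^2$ for all $u$. Then
\[
S_tg(y)\ge\frac{D(s+t)}{D(s)D(t)}\,p_t(x-y)\,g(x),\qquad t>0,\quad y\in\rn.
\]
\end{lemma}

\begin{proof}
In $S_tg(y)=\int g(z)p_t(z-y)\,dz$ we substitute $z=x+u$ and $z=x-u$, and take the mean of the two expressions. The inequality between the arithmetic and geometric means and \eqref{dup2} give
\begin{align*}
S_tg(y)&\ge\int\sqrt{g(x+u)g(x-u)}\,\sqrt{p_t(x-y+u)\,p_t(x-y-u)}\,du\\
&\ge g(x)\,p_t(x-y)\int f_s(u)f_t(u)\,du.
\end{align*}
It remains to note that $\int p_s^\sharp(u)p_t^\sharp(u)\,du=D(s+t)$.
\end{proof}

\section{The triangle inequality. Proof of Theorem~\ref{t1}}\label{smet}

\begin{lemma}\label{red}
Let $g$ be a function on an Abelian group with values in $[0,\infty)$, such that
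\begin{equation}\label{subq}
g(x+y)+g(x-y)\le2g(x)+2g(y)\quad\text{for all }x,y.
\end{equation}
Then $\sqrt{g(x+y)}\le\sqrt{g(x)}+\sqrt{g(y)}$ for all $x,y$.
\end{lemma}

\begin{proof}
With a pair $(x,y)$ associate the numbers
\[
A=g(x),\qquad C=g(y),\qquad B=\tfrac12\big(g(x+y)-g(x)-g(y)\big).
\]
The claim is that $B\le\sqrt{AC}$. If it fails, then for some $d>0$ there is a pair such that
\begin{equation}\label{bad}
B>0,\qquad B^2-AC\ge d^2.
\end{equation}
We show that from any such pair one obtains another pair satisfying \eqref{bad}, with the same $d$, for which $A+C$ is smaller by at least $d$. Since $A+C\ge0$ for all pairs, repeating this step gives a contradiction.

Interchanging $x$ and $y$ if necessary, assume that $A\ge C$. Then $B>C$ and $B\ge d$. Let $A',B',C'$ correspond to the pair $(x-y,y)$. We have $C'=C$, and \eqref{subq} gives
\[
A'=g(x-y)\le A+C-2B,\qquad B'=\tfrac12(A-A'-C)\ge B-C>0.
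\]
Therefore
\[
B'^2-A'C'\ge(B-C)^2-(A+C-2B)C=B^2-AC\ge d^2.
\]
Finally, $A'+C'\le A+C-(2B-C)\le A+C-d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Here $p_t=p_t^\sharp$. By Lemma~\ref{ldup} this function is positive, so $\delta_t$ is finite and \eqref{gauss} holds. Taking logarithms in \eqref{dup}, we get \eqref{par}. Lemma~\ref{red} with $g=\delta_t^2$ then gives
\[
\delta_t(x+y)\le\delta_t(x)+\delta_t(y).
\]
By \eqref{fpi}, $\delta_t$ is even and continuous, and it vanishes only at $0$, because $\pi_t$ is absolutely continuous. Moreover, $\delta_t(x)\to\infty$ as $\|x\|\to\infty$. Hence the closed balls are compact, and $\delta_t(x_j)\to0$ if and only if $x_j\to0$. This proves a).

By \eqref{dup2}, Lemma~\ref{conv} applies to $g=p_s$, for which $S_tg=p_{s+t}$. With $x+y$ in the place of $y$, it gives $f_{s+t}(x+y)\ge f_s(x)f_t(y)$. This is \eqref{action}.
\end{proof}

\section{Non-negative solutions. Proof of Theorem~\ref{t2}}\label{swid}

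In this section $X$ is an arbitrary L\'evy process. We need two auxiliary statements. The first is a consequence of Dynkin's formula, and is proved in Appendix~A.

\begin{proposition}\label{local}
Let $v$ be a non-negative solution, and let $I\subset(0,T)$ be a compact interval. For $r>0$ and $\theta,\theta-r\in I$ put
\[
w(\theta,r,y):=v(\theta,y)-\Ee v(\theta-r,y+X_r).
\]
Then $w\ge0$, and $w(\theta,r,y)/r\to0$ as $r\to0$, uniformly in $\theta$ and in $y$ from bounded sets.
\end{proposition}

The second statement prevents the loss of mass at infinity. Put
\[
A_{b,R}:=\Big\{\sup_{r\le b}\|X_r\|>R\Big\}\in\mathcal F_b.
\]
For fixed $b$ these events decrease to a null set as $R\to\infty$.

\begin{lemma}\label{exch}
For every Borel function $g\ge0$ and every $r\le2b$,
\[
\Ee\big[g(X_r);\,\|X_r\|>2R\big]\le2\,\Ee\big[g(X_r);\,A_{b,R}\big].
\]
\end{lemma}

\begin{proof}
If $\|X_r\|>2R$, then one of the vectors $X_{r/2}$ and $X_r-X_{r/2}$ has norm greater than $R$. They are independent and identically distributed, and $g(X_r)$ depends only on their sum. So the left-hand side is at most $2\Ee[g(X_r);\|X_{r/2}\|>R]$. Since $r/2\le b$, the claim follows.
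\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Fix $(t,x)$, and put $M_r:=v(t-r,x+X_r)$ for $0\le r<t$.

a) By Proposition~\ref{local} and the Markov property, $M$ is a non-negative supermartingale. We claim that
\begin{equation}\label{double}
\Ee M_b=\Ee M_{2b},\qquad0<2b<t.
\end{equation}
For an integer $l\ge1$ let $r_j=b+jb/l$, and for $0\le j<l$ put
\[
W_j:=M_{r_j}-\Ee\big[M_{r_{j+1}}\,|\,\mathcal F_{r_j}\big]=w(t-r_j,\,b/l,\,x+X_{r_j})\ge0.
\]
Each $W_j$ is a function of $X_{r_j}$, so Lemma~\ref{exch} gives
\[
\Ee M_b-\Ee M_{2b}=\sum_{j<l}\Ee W_j\le\sum_{j<l}\Ee\big[W_j;\|X_{r_j}\|\le2R\big]+2\sum_{j<l}\Ee\big[W_j;A_{b,R}\big].
\]
By Proposition~\ref{local}, the first sum on the right tends to $0$ as $l\to\infty$. Since $A_{b,R}\in\mathcal F_b\subset\mathcal F_{r_j}$, the second sum telescopes to $\Ee[M_b-M_{2b};A_{b,R}]$. Thus
\[
0\le\Ee M_b-\Ee M_{2b}\le2\,\Ee[M_b;A_{b,R}].
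\]
Letting $R\to\infty$, we get \eqref{double}.

Now let $0<r<t$. By \eqref{double}, the right continuity of $X$ and Fatou's lemma,
\[
\Ee M_r=\lim_{k\to\infty}\Ee M_{2^{-k}r}\ge v(t,x).
\]
The opposite inequality holds because $M$ is a supermartingale. So $v$ is caloric.

b) If $v$ is caloric, then $M$ is a martingale. For $t/2\le r<t$, Lemma~\ref{exch} yields
\[
\Ee\big[M_r;\|X_r\|>2R\big]\le2\,\Ee\big[M_r;A_{t/2,R}\big]=2\,\Ee\big[M_{t/2};A_{t/2,R}\big]=:\eps(R),
\]
and $\eps(R)\to0$ as $R\to\infty$. Take continuous compactly supported functions $\chi_R$ with values in $[0,1]$, increasing in $R$, such that $\chi_R(z)=1$ for $\|z\|\le2R$. Then
\begin{equation}\label{tight}
v(t,x)-\eps(R)\le\Ee\big[\chi_R(X_{t-s})\,v(s,x+X_{t-s})\big]\le v(t,x),\qquad0<s\le t/2.
\end{equation}
Suppose that $v$ is continuous up to time $0$. Since $X_{t-}=X_t$ a.s., the middle term tends to $\Ee[\chi_R(X_t)v(0,x+X_t)]$ as $s\to0$, by bounded convergence. It remains to let $R\to\infty$.

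c) Under \textbf{B}, the middle term in \eqref{tight} equals $\int\chi_R(z-x)p_{t-s}(z-x)v(s,z)\,dz$. The density is jointly continuous, and it is positive by Lemma~\ref{ldup}. So the upper bound in \eqref{tight} shows that the measures $v(s,z)\,dz$ stay bounded on every compact set as $s\to0$. Let $\varpi$ be their vague limit along some sequence $s_k\to0$. For each $(t,x)$ we pass to the limit in \eqref{tight} along this sequence, and then let $R\to\infty$.
\end{proof}

\section{Harnack and Li--Yau inequalities. Proofs of Theorems~\ref{t3}--\ref{t5}}\label{shar}

\begin{proof}[Proof of Theorem~\ref{t3}]
For $0<\eps<t$, inequality \eqref{dup2} and the Cauchy--Schwarz inequality give
\begin{align*}
f_{t-\eps}(u)\,v(t,x)&\le\int v(\eps,z)\sqrt{p_{t-\eps}(z-x-u)\,p_{t-\eps}(z-x+u)}\,dz\\
&\le\sqrt{v(t,x+u)\,v(t,x-u)}.
\end{align*}
Letting $\eps\to0$, we get \eqref{ham}. Therefore Lemma~\ref{conv} applies to $g=v(s,\cdot)$, with $t-s$ in the place of $t$. Since $S_{t-s}g=v(t,\cdot)$, this proves \eqref{har}.
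\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
\emph{1. The inequalities.} Write $Q=\sum_il_il_i^{\top}$. For each of the vectors $l=l_i$, the number $c:=\int(\xi\cdot l)^2\pi_t(d\xi)$ is finite by \eqref{Dpi}, and $f_t(\eps l)\ge1-c\eps^2/2$ by \eqref{fpi}. Take logarithms in \eqref{ham} with $u=\eps l$, divide by $\eps^2$ and let $\eps\to0$. This gives $(l\cdot\nabla)^2\ln v\ge-c$. Summing over $i$, we get
\begin{equation}\label{gpart}
\sum_{j,k}Q_{jk}\,\prt_j\prt_k\ln v\ge-\int\xi\cdot Q\xi\,\pi_t(d\xi).
\end{equation}
Put $R(u):=v(t,x+u)/v(t,x)$, so that $\sqrt{R(u)R(-u)}\ge f_t(u)$ by \eqref{ham}. Then the jump part of $L\ln v$ is at least $-\int\delta_t^2\,d\mu$, and \eqref{ly2} follows. Further,
\[
\frac{R(u)+R(-u)}2-1\ge\frac12\Big(\sqrt{R(u)}-\sqrt{R(-u)}\Big)^2-\big(1-f_t(u)\big).
\]
We insert this and \eqref{gpart} into the identity
\[
\frac{\prt_tv}v=\frac{Lv}v=\sum_{j,k}Q_{jk}\,\prt_j\prt_k\ln v+\frac{\nabla v\cdot Q\nabla v}{v^2}+\int\Big(\frac{R(u)+R(-u)}2-1\Big)\mu(du).
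\]
In view of \eqref{Dpi}, the result is \eqref{ly1}.

\emph{2. Optimality.} The function $v_\eps(t,x):=(p_t*\gamma_\eps)(x)$ is a positive solution. It is even in $x$, it is maximal at $x=0$, and it tends to $p_t(x)$ as $\eps\to0$. Let $\pi_t^\eps$ be the probability measure proportional to $e^{-\eps\|\xi\|^2}\pi_t(d\xi)$. At $x=0$ the left-hand side of \eqref{ly1} equals $\int q\,d\pi_t^\eps$, which tends to $-D'(t)/D(t)$. The left-hand side of \eqref{ly2} equals
\[
\int\xi\cdot Q\xi\,\pi_t^\eps(d\xi)+\int\ln\frac{v_\eps(t,0)}{v_\eps(t,u)}\,\mu(du).
\]
By Fatou's lemma, its lower limit is at least the right-hand side of \eqref{ly2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t5}]
Put $u=x-y$, $\delta=\delta_t(u)$ and $\ell(z)=p_t(z-x)/p_t(z-y)$. By \eqref{dup}, the sequence
\[
j\mapsto\ln p_t(z-y-ju)+j^2\delta^2
\]
is convex for each $z$. Comparing its values at $j=0,1,k$, we get
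\[
\ell(z)^{k-1}p_t(z-x)\le e^{k(k-1)\delta^2}\,p_t(z-y-ku).
\]
So $\int\ell(z)^{k-1}p_t(z-x)\,dz\le e^{k(k-1)\delta^2}$. Let $r'=r/(r-1)\in(1,k]$. By Jensen's inequality,
\[
\int\ell(z)^{r'}p_t(z-y)\,dz=\int\ell(z)^{r'-1}p_t(z-x)\,dz\le e^{k(r'-1)\delta^2}.
\]
H\"older's inequality now gives
\[
S_tg(x)=\int g(z)\ell(z)p_t(z-y)\,dz\le\big(S_t(g^r)(y)\big)^{1/r}e^{k\delta^2(r'-1)/r'}.
\]
Since $(r'-1)/r'=1/r$, the theorem follows.
\end{proof}

\section{Upper and lower bounds. Proofs of Theorems~\ref{t6}, \ref{t7} and Corollary~\ref{cor}}\label{sbounds}

\begin{proof}[Proof of Theorem~\ref{t6}]
Statement i) implies iii) by \eqref{har0}, and iii) implies i) on taking $v(t,x)=p_t(x)$. We always have $1\ge\int_{B_t}p_t\ge e^{-1}D(t)|B_t|$. So ii) means that $D(t)|B_t|\ge c>0$. This implies i), because
\[
D(2t)=\int p_t(x)^2dx\ge e^{-2}D(t)^2|B_t|.
\]
Conversely, suppose that i) holds. The function $\ln D$ is convex by H\"older's inequality. Comparing its slopes on $[t/2,t]$ and $[t,t+s]$, we get $D(t+s)\ge C^{-2s/t}D(t)$. Take $s=2^{-k}t$, where $k=k(C)$ is so large that $C^{-2s/t}\ge1/2$. Then
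\[
\frac12\le\frac{D(t+s)}{D(t)}=\int f_t(x)p_s(x)\,dx\le D(s)|B_t|+e^{-1}\le C^kD(t)|B_t|+e^{-1}.
\]
Since $e^{-1}<1/2$, this proves ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
a) By the triangle inequality and \eqref{fpi}, for large integers $k$
\[
\delta_t^2(x)\le k^2\delta_t^2(x/k)\le-k^2\ln\Big(1-\frac{\sigma_t^2\|x\|^2}{2k^2}\Big).
\]
Letting $k\to\infty$, we get $\delta_t(x)\le\sigma_t\|x\|/\sqrt2$. One more application of the triangle inequality gives the Lipschitz property. The bounds for $p_t$ and $\nabla p_t$ follow from \eqref{gauss}.

b) We use the following facts from \cite[Sections~3.1 and 3.2]{KK17}. Under \textbf{A1}, the exponent $q$ is bounded below by a positive power of $\|\xi\|$ at infinity, and for $t\in(0,1]$ one has $p_t(0)\asymp\rho_t^n$ and $|\Delta p_t(0)|\le C\rho_t^{n+2}$. So \textbf{B} holds, and $\sigma_t^2=-\Delta p_t(0)/p_t(0)\le C\rho_t^2$.

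Let $U=\{z:\|z-x\|\le1/\rho_t\}$. Then $p_t(0)|U|\asymp1$, and $|\delta_t(z)-\delta_t(x)|\le C$ on $U$ by a). Integrating \eqref{gauss} over $U$, we obtain
\[
(\delta_t(x)-C)_+^2-C\le-\ln\Pp(X_t\in U)\le(\delta_t(x)+C)^2+C,
\]
which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t7}]
Since $p_r$ need not be twice differentiable, fix $\eps>0$ and put
\[
D_\eps(r):=(p_r*\gamma_\eps)(0),\qquad F_r:=\frac{p_r*\gamma_\eps}{D_\eps(r)}.
\]
The Fourier representation shows that $r\mapsto F_r$ is continuously differentiable with values in $C_\infty^2(\rn)$, that $F_r\le1$, and that $\prt_r(p_r*\gamma_\eps)=L(p_r*\gamma_\eps)$. In particular,
\[
N(r):=-\frac{D_\eps'(r)}{D_\eps(r)}=\int(1-F_r(u))\,\mu(du).
\]
The function $p_r*\gamma_\eps$ is the density at time $1$ of the symmetric process with the triplet $(0,\eps I,r\mu)$. Hence \eqref{dup2} implies
\[
H_r(z,u):=\tfrac12\big(F_r(z+u)+F_r(z-u)\big)-F_r(z)F_r(u)\ge0.
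\]
We have
\[
\int H_r(z,u)\,\mu(du)=LF_r(z)+N(r)F_r(z)=\prt_rF_r(z).
\]
On the other hand, for $F_r^y:=F_r(\cdot-y)$,
\[
\mathcal LF_r^y(z)=\int H_r(z-y,u)\,m(z,u)\mu(du)-F_r^y(z)\int(1-F_r(u))\,m(z,u)\mu(du).
\]
Both integrands are non-negative, and therefore
\begin{equation}\label{barrier}
b_1\prt_rF_r^y-b_2N(r)F_r^y\le\mathcal LF_r^y\le b_2\prt_rF_r^y-b_1N(r)F_r^y.
\end{equation}
For $\tau\in[0,t]$ define
\[
w_+(\tau,z):=D_\eps(s+b_2\tau)^{b_1/b_2}F^y_{s+b_2\tau}(z),\qquad
w_-(\tau,z):=D_\eps(s+b_1\tau)^{b_2/b_1}F^y_{s+b_1\tau}(z).
\]
Then \eqref{barrier} says that $\mathcal Lw_+\le\prt_\tau w_+$ and $\mathcal Lw_-\ge\prt_\tau w_-$. The martingale problem gives
\[
\Ee w_\pm(0,Y_t)-w_\pm(t,x)=\int_0^t\Ee\big(\mathcal Lw_\pm-\prt_\tau w_\pm\big)(t-\tau,Y_\tau)\,d\tau.
\]
Thus $\Ee w_+(0,Y_t)\le w_+(t,x)$ and $\Ee w_-(0,Y_t)\ge w_-(t,x)$. These are the required bounds with $D_\eps$ and $F_r$ in the place of $D$ and $f_r$. It remains to let $\eps\to0$, since $p_r*\gamma_\eps\to p_r$ uniformly for each $r>0$.
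\end{proof}

\section*{Appendix A}

\begin{proof}[Proof of Proposition~\ref{local}]
Take smooth functions $\zeta_k$ such that $\I_{\{\|y\|\le k\}}\le\zeta_k(y)\le\I_{\{\|y\|\le k+1\}}$, and put
\[
v_k(\theta,y):=\zeta_k(y)v(\theta,y),\qquad h_k:=(\prt_\theta-L)v_k.
\]
The function $h_k$ is continuous on $I\times\rn$ and bounded there by some constant $C_k$. For $\|y\|<k-1$, the equation for $v$ gives
\[
h_k(\theta,y)=\int_{\|u\|>1}\big(1-\zeta_k(y+u)\big)v(\theta,y+u)\,\mu(du).
\]
This expression is non-negative and decreases to $0$ as $k\to\infty$. By Dini's theorem, $h_k\to0$ uniformly on compact subsets of $I\times\rn$. For every stopping time $\tau\le r$, Dynkin's formula reads
\begin{equation}\label{dyn}
v_k(\theta,y)-\Ee v_k(\theta-\tau,y+X_\tau)=\Ee\int_0^\tau h_k(\theta-s,y+X_s)\,ds.
\end{equation}

Let $\tau_R=\inf\{s:\|X_s\|>R\}$, and take $\tau=r\wedge\tau_R$ and $k>\|y\|+R+1$. Then the right-hand side of \eqref{dyn} is non-negative, so
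\[
v(\theta,y)\ge\Ee\big[v(\theta-r,y+X_r);\,\tau_R>r\big].
\]
Letting $R\to\infty$, we get $w\ge0$.

Now take $\tau=r$, $\|y\|\le R$ and $k>R+2$. Since $v_k\le v$, formula \eqref{dyn} yields
\[
\frac{w(\theta,r,y)}r\le\sup_{\theta'\in I,\ \|z\|\le R+1}h_k(\theta',z)+C_k\sup_{s\le r}\Pp(\|X_s\|>1).
\]
We let $r\to0$, and then $k\to\infty$.
\end{proof}

\end{document}
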